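# Simple Lie groups that do not embed into the trace class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a connected simple Lie group embeds quasi-isometrically into the trace class if and only if its real rank is zero or one, and we obtain the same dichotomy over non-archimedean local fields. Lattices of higher rank, such as $\mathrm{SL}_3(\mathbb Z)$, have no bi-Lipschitz embedding into the predual of any von Neumann algebra. They embed into a Banach lattice or a unitary ideal exactly when that space has no finite cotype. Cut measures are not available for noncommutative targets, and we replace them by a unique continuation theorem.

## 1. Introduction

This article concerns the question of which Banach spaces contain a quasi-isometric copy of a simple Lie group of higher rank, or of one of its lattices. Uniformly convex spaces do not, because these groups contain binary trees [6]. Spaces without finite cotype do, because they contain every locally finite metric space [2]. The basic spaces between these extremes are $L^1$ and its noncommutative analogue, the trace class $S_1$. Groups of rank one embed into both [7]. Our main goal is to show that groups of higher rank embed into neither, nor into any other noncommutative $L^1$-space.

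Throughout, a *simple group* is either a connected simple Lie group, with arbitrary centre, or the group of $\mathbb F$-points of a connected almost $\mathbb F$-simple algebraic group over a non-archimedean local field $\mathbb F$. Its *rank* is its real rank or its $\mathbb F$-rank. We first recall what is known.

Cheeger and Kleiner proved that the Heisenberg group does not embed into $L^1$ [8], [9], and this was extended to all groups of polynomial growth that are not virtually abelian in [10]. These results do not apply to symmetric spaces or buildings, since the Heisenberg group has no quasi-isometric embedding into a CAT(0) space [21]. The planar lamplighter group was recently excluded from $L^1$ by showing that it is not of negative type [1].

For symmetric spaces and Euclidean buildings, small powers of the metric embed into finite products of trees [14]. Products of trees embed into them [4], [11], and Haettel showed that the irreducible ones of higher rank are not coarse median [12]. We have not found the embedding question for these spaces answered in the literature, even for $L^1$.

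The trace class is a more difficult target. It does not embed into $L^1$, and its distances are not superpositions of cut metrics, on which the arguments of [8], [9] and [10] rest. We refer to [13] and [20] for its metric geometry.

Our main results are the following.

**Theorem 5.1.** *For a simple group $G$, the following are equivalent.*

1. *The rank of $G$ is zero or one.*
2. *$G$ embeds quasi-isometrically into $S_1$.*
3. *$G$ embeds quasi-isometrically into the predual of some von Neumann algebra.*
4. *$G$ embeds quasi-isometrically into some Banach lattice or unitary ideal of finite cotype.*

**Theorem 5.2.** *Let $\Gamma$ be a lattice in a simple group of rank at least two. Then $\Gamma$ has no bi-Lipschitz embedding into the predual of a von Neumann algebra. Moreover, the infimum of the distortions of embeddings of its ball of radius $R$ into such spaces tends to infinity with $R$.*

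**Theorem 5.3.** *Let $\Gamma$ be as above, and let $E$ be a Banach lattice or a unitary ideal. Then $\Gamma$ has a bi-Lipschitz embedding into $E$ if and only if $E$ has no finite cotype.*

The outline of the proof, namely to differentiate and then classify the extremal maps, is that of Cheeger and Kleiner [9] and of Lee and Raghavendra [16]. We also use Gromov's averaging over an amenable group (see [19]) and Shalom's induction for non-uniform lattices [23]. The classification step is different from theirs. We prove that two extremal planes which agree on a half-plane can differ only by a function of the distance to its boundary (Proposition 3.4). For this, we turn the polar decomposition of the gradient into a transport equation with commuting self-adjoint coefficients. Applied to five flats of a rank two group, the result forces a commutator to act trivially.

The argument uses ultraproducts and gives no rate in Theorem 5.2. It makes no claim about general Banach spaces of finite cotype.

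Section 2 contains preliminaries and introduces a class of spaces that covers all our targets. Section 3 treats $\mathrm{SL}_3$ and $\mathrm{Sp}_4$. In Section 4, we pass to other simple groups and to lattices, and Section 5 assembles the main results.

## 2. Preliminaries

### 2.1. Quasi-isometric embeddings

A compactly generated group carries the left-invariant word metric $d$ of a compact symmetric generating set, and we write $|g|=d(1,g)$. A map $f$ into a Banach space is a *quasi-isometric embedding with constant $L$* if
$$L^{-1}d(g,g')-L\le\|f(g)-f(g')\|\le L\,d(g,g')+L$$
for all $g,g'$. We fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

### 2.2. Simple groups and their lattices

We use the following standard facts.

**(G1)** Let $\mathbf G$ be a connected almost simple group of rank at least two over a local field $\mathbb F$. There is an $\mathbb F$-homomorphism with finite kernel from $\mathrm{SL}_3$ or $\mathrm{Sp}_4$ to $\mathbf G$ ([5], [18, Proposition I.1.6.2]). It is a quasi-isometric embedding on $\mathbb F$-points. Indeed, by the Cartan decomposition, word length is comparable with the logarithm of the norm in any representation with finite kernel.

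**(G2)** Let $G=KAN$ be a connected simple Lie group with centre $Z$. Then $Z\times AN$ is closed and cocompact in $G$. Hence $Z$ is undistorted, and $G$ is quasi-isometric to the product of $Z$ and the symmetric space. If $G$ is non-compact and $\Gamma$ is a lattice, then $\Gamma\cap Z$ has finite index in $Z$, and the image of $\Gamma$ in $G/Z$ is a lattice [22, Chapter V].

**(G3)** Simple groups of rank at least two have property (T), so their lattices are finitely generated [3]. In the algebraic case, the word metric of a lattice is quasi-isometric to the metric induced from the ambient group [17].

### 2.3. Polar modules

Let $\mathcal A$ be a unital $C^*$-algebra. A *unit column* is a pair $\mathbf u=(u_1,u_2)\in\mathcal A^2$ with $u_1^*u_1+u_2^*u_2\le1$. If $\mathbf u$ and $\mathbf v$ are unit columns, then $u_1^*v_1+u_2^*v_2$ is a contraction.

Let $E$ be a complex Banach space and a unital $\mathcal A$-bimodule, with $\|b\xi c\|\le\|b\|\|\xi\|\|c\|$. Suppose that $E$ has an isometric conjugate-linear involution with $(b\xi c)^*=c^*\xi^*b^*$, and denote its Hermitian part by $E_h$. Let $E_+\subset E_h$ be a closed convex cone such that $bE_+b^*\subset E_+$ for all $b\in\mathcal A$.

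**Definition 2.1.** Let $1\le q<\infty$. We call $E$ a *$q$-polar module* if the following hold.

- **(M)** $\|\xi+\eta\|^q\ge\|\xi\|^q+\|\eta\|^q$ for all $\xi,\eta\in E_+$.
- **(P)** For every $\boldsymbol\xi=(\xi_1,\xi_2)\in E^2$, there is a unit column $\mathbf u$ such that $\rho=u_1^*\xi_1+u_2^*\xi_2$ lies in $E_+$ and $\xi_i=u_i\rho$ for $i=1,2$.

We call $\mathbf u$ a *polar part* and $\rho$ a *modulus* of $\boldsymbol\xi$. A *polar module* is a $q$-polar module for some $q$.

We norm $E^2$ by
$$\|\boldsymbol\xi\|=\sup\{\|v_1^*\xi_1+v_2^*\xi_2\| : \mathbf v\text{ a unit column}\}.$$
Then $\|\boldsymbol\xi\|=\|\rho\|$ for every modulus $\rho$, and $\max_i\|\xi_i\|\le\|\boldsymbol\xi\|\le\|\xi_1\|+\|\xi_2\|$.

By (M), we have $E_+\cap(-E_+)=\{0\}$. By the Hahn–Banach theorem, the bounded Hermitian functionals that are non-negative on $E_+$ therefore separate the points of $E_h$. We call these functionals *positive*.

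**Lemma 2.2.** *Countable $\ell^1$-sums and ultraproducts of $q$-polar modules are $q$-polar modules. The norm of a pair is the sum, respectively the limit, of the norms of its coordinates. If all finite subsets of a countable metric space embed quasi-isometrically into $q$-polar modules with the same constant, then the whole space embeds into a $q$-polar module.*

*Proof.* Take the product, respectively the ultraproduct, of the $C^*$-algebras, and define the cone and the polar decompositions coordinatewise. For sums, (M) follows from Minkowski's inequality. For ultraproducts, it passes to the limit. The formulas for pairs follow from $\|\boldsymbol\xi\|=\|\rho\|$. For the last assertion, take the ultraproduct of embeddings of an exhausting sequence of finite sets, translated so as to vanish at a base point. ∎

### 2.4. Examples

Let $X$ be a Banach space with a $1$-symmetric basis. The *unitary ideal* $S_X$ consists of the compact operators on $\ell^2$ whose singular values lie in $X$, with the norm of that sequence [24]. It contains $X$ as the diagonal operators.

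**Lemma 2.3.**

1. *The predual of a von Neumann algebra is a $1$-polar module.*
2. *A separable Banach lattice of finite cotype is isomorphic to a real subspace of a polar module.*
3. *A unitary ideal of finite cotype is isomorphic to a polar module.*

*Proof.* (1) Let $\mathcal A=M$ act on $M_*$ by $(b\xi c)(m)=\xi(cmb)$, with the usual involution and cone. The norm is additive on positive functionals, which gives (M).

Given $\xi_1,\xi_2$, define a normal functional on $M_2(M)$ by $\Phi(m)=\xi_1(m_{11})+\xi_2(m_{12})$. It has a polar decomposition $\Phi=U|\Phi|$ with $|\Phi|=U^*\Phi$ [25, Theorem III.4.2]. Since $\Phi e_{11}=\Phi$, we have $|\Phi|(m)=\rho(m_{11})$ for some positive $\rho\in M_*$. Then (P) holds with $u_i=U_{i1}$.

(2) Let $X$ have cotype $q$, and put
$$\|\xi\|'=\sup\Big\{\Big(\sum_j\|\xi_j\|^q\Big)^{1/q} : \xi_j\ge0,\ \sum_j\xi_j\le|\xi|\Big\}.$$
The cotype inequality gives $\|\xi\|\le\|\xi\|'\le C\|\xi\|$. The Riesz decomposition property shows that $\|\cdot\|'$ is a lattice norm, and it clearly satisfies (M).

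As $X$ is separable and does not contain $c_0$, it is order continuous and has a weak unit. It can therefore be represented as an order ideal of functions on a probability space [26, Theorem 1.b.14]. Its complexification is an $L^\infty$-module, and (P) holds with $\rho=(|\xi_1|^2+|\xi_2|^2)^{1/2}$ and $u_i=\xi_i/\rho$, where $0/0=0$.

(3) The space $X$ has finite cotype, and the renorming in (2) preserves its symmetry. So we may assume that $X$ satisfies (M). Take $\mathcal A=B(\ell^2)$. Then (P) is the polar decomposition of a column operator.

For $\xi,\eta\ge0$, let $c$ be the column with entries $\xi^{1/2}$ and $\eta^{1/2}$. We have $c^*c=\xi+\eta$, and $\xi\oplus\eta$ is the average of $cc^*$ and a unitary conjugate of it. Hence
$$\|\xi+\eta\|^q\ge\|\xi\oplus\eta\|^q\ge\|\xi\|^q+\|\eta\|^q. \qquad ∎$$

## 3. The groups $\mathrm{SL}_3(\mathbb F)$ and $\mathrm{Sp}_4(\mathbb F)$ do not embed into polar modules

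Let $\mathbb F$ be $\mathbb R$ or a non-archimedean local field. Choose $\varpi\in\mathbb F$ with $0<|\varpi|<1$, taking $\varpi=1/2$ if $\mathbb F=\mathbb R$. In $\mathrm{SL}_3(\mathbb F)$, put
$$x=1+e_{12},\qquad y=1+e_{23},$$
$$a_1=\operatorname{diag}(\varpi^{-2},\varpi,\varpi),\qquad a_2=\operatorname{diag}(\varpi^{-1},\varpi^{-1},\varpi^2).$$
In $\mathrm{Sp}_4(\mathbb F)$, defined by the form $e_{14}+e_{23}-e_{32}-e_{41}$, put
$$x=1+e_{12}-e_{34},\qquad y=1+e_{23},$$
$$a_1=\operatorname{diag}(\varpi^{-2},1,1,\varpi^2),\qquad a_2=\operatorname{diag}(\varpi^{-1},\varpi^{-1},\varpi,\varpi).$$
In either case, let $\Lambda$ be the subgroup generated by $x,y,a_1,a_2$, with the metric **induced from the ambient group**. It is countable and solvable, hence amenable. We prove the following stronger form of the statement in the title of this section.

**Theorem 3.1.** *The space $\Lambda$ has no quasi-isometric embedding into a polar module.*

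Define $z$ by $xy=yxz$. For $p\in\mathbb Z^2$ and $g\in\Lambda$, put
$$a(p)=a_1^{p_1}a_2^{p_2},\qquad \delta(g,p)=d(ga(p),a(p))=|a(p)^{-1}ga(p)|.$$
Let $\mathcal C\subset\mathbb R^2$ be the open cone given by $p_1+p_2>0$ and $2p_1+p_2>0$.

**Lemma 3.2.** *The functions $\delta(x,\cdot)$, $\delta(y,\cdot)$ and $\delta(z,\cdot)$ are bounded on $\{p_1\ge0\}$, $\{p_2\ge0\}$ and $\mathcal C$, respectively. Moreover,*
$$\liminf_{n\to\infty}\frac{\delta(z,(-n,-n))}{n}>0.$$

*Proof.* In $\mathrm{SL}_3$, put $s=\varpi^{3p_1}$ and $t=\varpi^{3p_2}$. Conjugation by $a(p)^{-1}$ takes $x,y,z$ to
$$1+se_{12},\qquad 1+te_{23},\qquad 1+st\,e_{13}.$$
In $\mathrm{Sp}_4$, put $s=\varpi^{2p_1}$ and $t=\varpi^{2p_2}$. The conjugates are then
$$1+s(e_{12}-e_{34}),\qquad 1+te_{23},\qquad 1+st(e_{13}+e_{24})-s^2t\,e_{14}.$$
This gives the boundedness. At $p=(-n,-n)$, the entry $st$ grows exponentially in $n$, and $|g|\ge c\log\|g\|$ for some $c>0$. ∎

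We now describe the maps that arise by differentiation. Let $E$ be a polar module, and let $f:\mathbb R^2\to E_h$ be Lipschitz. Write $\mathcal D$ for the space of real smooth compactly supported functions on $\mathbb R^2$. For $\phi\in\mathcal D$, put
$$\partial_if(\phi)=-\int f\,\partial_i\phi,\qquad \nabla f(\phi)=(\partial_1f(\phi),\partial_2f(\phi)).$$
Difference quotients show that $\|\partial_if(\phi)\|\le\operatorname{Lip}(f)\|\phi\|_1$. Thus these expressions extend to all real $\phi\in L^1(\mathbb R^2)$.

**Definition 3.3.** The map $f$ is *aligned* if there is a constant $c\ge0$ such that $\|\nabla f(\phi)\|=c\int\phi$ for all non-negative $\phi\in\mathcal D$.

By density, the same identity then holds for all non-negative $\phi\in L^1(\mathbb R^2)$. The definition is symmetric in the two coordinates. Let $H=\{p\in\mathbb R^2:p_1>0\}$.

**Proposition 3.4.** *Let $f,f':\mathbb R^2\to E_h$ be aligned maps that agree on $H$. Then $f-f'$ depends only on $p_1$.*

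We defer the proof, and first deduce Theorem 3.1 with the help of the next lemma.

**Lemma 3.5.** *Suppose that $\Lambda$ embeds quasi-isometrically into a polar module. Then there are a polar module $E$ and aligned maps $f_g:\mathbb R^2\to E_h$, for $g\in\Lambda$, such that*

1. *$f_{gx}=f_g$ on $\{p_1\ge0\}$ and $f_{gy}=f_g$ on $\{p_2\ge0\}$;*
2. *$f_{xy}=f_{yx}$ on $\mathcal C$;*
3. *$f_{xy}(-1,-1)\ne f_{yx}(-1,-1)$.*

*Proof.* Let $f$ be a quasi-isometric embedding. Replacing it by $(\operatorname{Re}f,\operatorname{Im}f)$ in an $\ell^1$-sum, we may assume that its values are Hermitian. The function
$$Df(g)=\big(f(ga_1)-f(g),\,f(ga_2)-f(g)\big)$$
is bounded.

*Averaging.* Choose right Følner sets $F_n\subset\Lambda$, and define
$$\tilde f(g)=\Big(\big(|F_n|^{-1}(f(kg)-f(k))\big)_{k\in F_n}\Big)_{\mathcal U}.$$
By Lemma 2.2, this map takes values in a polar module. It is a quasi-isometric embedding because $d$ is left-invariant. For a finitely supported $\mu:\mathbb Z^2\to\mathbb R$, consider
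$$N(\mu)=\Big\|\sum_p\mu(p)D\tilde f(ga(p))\Big\|=\lim_{\mathcal U}\frac1{|F_n|}\sum_{k\in F_n}\Big\|\sum_p\mu(p)Df(kga(p))\Big\|.$$
The summand on the right is a bounded function of $kg$, so $N(\mu)$ does not depend on $g$. Hence $N$ is a translation-invariant seminorm, and $N(\mu)\le C\|\mu\|_1$.

Let $c$ be the infimum of $N$ over the finitely supported probability measures. For a non-negative $\phi\in\mathcal D$, put $\mu_n(p)=n^{-2}\phi(p/n)$. For every such probability measure $\nu$, we have $\|\mu_n*\nu-\mu_n\|_1\to0$. Consequently,
$$c\|\mu_n\|_1\le N(\mu_n)\le N(\mu_n*\nu)+o(1)\le\|\mu_n\|_1N(\nu)+o(1).$$
It follows that $N(\mu_n)\to c\int\phi$.

*Rescaling.* For $p\in\mathbb R^2$, put
$$f_{g,n}(p)=n^{-1}\tilde f\big(ga(\lfloor np\rfloor)\big),\qquad f_g(p)=(f_{g,n}(p))_{\mathcal U}.$$
The maps $f_g$ take values in an ultrapower $E$, which is a polar module. We have
$$\|f_{g,n}(p)-f_{g,n}(p')\|\le C(|p-p'|+1/n).$$
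Thus $f_g$ is Lipschitz. The same estimate shows that the integral of $f_{g,n}$ against a test function is approximated by fixed Riemann sums, uniformly for large $n$. Such integrals therefore commute with the ultralimit. Summation by parts now gives
$$\nabla f_g(\phi)=\Big(\sum_p\mu_n(p)D\tilde f(ga(p))\Big)_{\mathcal U}.$$
Hence $\|\nabla f_g(\phi)\|=c\int\phi$, and $f_g$ is aligned.

Finally, $d(gg'a(p),ga(p))=\delta(g',p)$ for all $g,g'\in\Lambda$, and $xy=yxz$. Assertions (1)–(3) therefore follow from Lemma 3.2. ∎

*Proof of Theorem 3.1, assuming Proposition 3.4.* Suppose that an embedding exists, and take the maps of Lemma 3.5. Put
$$\Phi=(f_x-f_1)-(f_{yx}-f_y),\qquad \Psi=(f_{xy}-f_x)-(f_y-f_1).$$
By Proposition 3.4, the map $\Phi$ depends only on $p_1$, and it vanishes for $p_1\ge0$. With the coordinates exchanged, the proposition shows that $\Psi$ depends only on $p_2$, and it vanishes for $p_2\ge0$. Moreover,
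$$\Phi(p_1)+\Psi(p_2)=f_{xy}(p)-f_{yx}(p),$$
and the right-hand side vanishes on $\mathcal C$.

Fixing $p_2$ and taking $p_1$ large gives $\Psi(p_2)=0$. Fixing $p_1$ and taking $p_2$ large gives $\Phi(p_1)=0$. Hence $f_{xy}=f_{yx}$ everywhere, which contradicts Lemma 3.5(3). ∎

It remains to prove Proposition 3.4. The first step analyses equality in the triangle inequality.

**Lemma 3.6.** *The modulus of a pair is unique. If $\|\boldsymbol\xi+\boldsymbol\eta\|=\|\boldsymbol\xi\|+\|\boldsymbol\eta\|$, then every polar part of $\boldsymbol\xi+\boldsymbol\eta$ is a polar part of $\boldsymbol\xi$.*

*Proof.* Let $(\mathbf v,\rho)$, $(\mathbf v',\rho')$ and $(\mathbf u,\rho_0)$ be polar decompositions of $\boldsymbol\xi$, $\boldsymbol\eta$ and $\boldsymbol\xi+\boldsymbol\eta$. Put $k=\sum_iu_i^*v_i$ and $k'=\sum_iu_i^*v_i'$. These are contractions, and $\rho_0=k\rho+k'\rho'$ is Hermitian. Expanding, we obtain
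$$2\rho_0+(1-k)\rho(1-k)^*+(1-k')\rho'(1-k')^*=\rho+k\rho k^*+\rho'+k'\rho'k'^*.$$
The right-hand side has norm at most $2\|\rho\|+2\|\rho'\|=\|2\rho_0\|$. By (M), it follows that $b\rho b^*=0$, where $b=1-k$.

For $|\zeta|=1$ and $s>0$, the element $s^{-1}(b+s\zeta)\rho(b+s\zeta)^*$ lies in $E_+$. Letting $s\to0$ gives $\bar\zeta b\rho+\zeta\rho b^*\in E_+$. Taking $\zeta=\pm1,\pm i$, we conclude that $b\rho=0$, that is, $k\rho=\rho$.

Put $c_n=n^{-1}\sum_{j=0}^{n-1}k^j$. Then $c_n\rho=\rho$ and $\|(1-k)c_n\|\le2/n$. Since
$$\sum_i(u_i-v_i)^*(u_i-v_i)\le2-k-k^*,$$
we have $\|(u_i-v_i)c_n\|^2\le4/n$. Hence $(u_i-v_i)\rho=0$. Thus $\xi_i=u_i\rho$ and $\sum_iu_i^*\xi_i=k\rho=\rho$, as required. Taking $\boldsymbol\eta=0$ gives $\rho_0=\rho$, which is the uniqueness. ∎

Put $w(p)=e^{-|p|}$. Let $\mathcal L$ be the space of real measurable functions on $\mathbb R^2$ that are bounded in absolute value by a multiple of $w$. Sesquilinear forms are linear in the first variable.

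**Definition 3.7.** Let $\mathbf u$ be a unit column. A *$\mathbf u$-flow* is a real-linear map $\phi\mapsto Q_\phi$ from $\mathcal L$ to the bounded Hermitian forms on $\mathcal A$ such that, for all $b,c\in\mathcal A$:

- **(F1)** $Q_\phi(b,b)\ge0$ if $\phi\ge0$;
- **(F2)** $Q_\phi(u_i^*b,c)=Q_\phi(b,u_i^*c)$ for $i=1,2$;
- **(F3)** $Q_\phi(b,c)=\sum_iQ_\phi(u_i^*u_ib,c)$;
- **(F4)** $Q_{\partial_2\phi}(u_1^*b,c)=Q_{\partial_1\phi}(u_2^*b,c)$ if $\phi\in\mathcal D$.

Two flows *agree on $H$* if they coincide at every $\phi\in\mathcal L$ that vanishes outside $H$.

Flows can be realised on a Hilbert space. The boundedness argument below is the classical one for symmetrisable operators [15].

**Lemma 3.8.** *Let $Q,Q'$ be $\mathbf u$-flows, and let $\mathcal H$ be the Hilbert space obtained from $\mathcal A$ with the form $Q_w+Q'_w$.*

1. *The maps $b\mapsto u_i^*b$ induce self-adjoint contractions $h_i$ on $\mathcal H$, and $\ker h_1\cap\ker h_2=\{0\}$.*
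2. *There are bounded self-adjoint operators $S(\phi)$ with $Q_\phi(b,c)=\langle S(\phi)b,c\rangle$. They commute with $h_1$ and $h_2$, and $S(\partial_2\phi)h_1=S(\partial_1\phi)h_2$ for $\phi\in\mathcal D$. The same holds for $Q'$, with operators $S'(\phi)$.*

*Proof.* By (F2) and the Cauchy–Schwarz inequality,
$$\|u_i^*b\|_{\mathcal H}^2\le\|(u_i^*)^2b\|_{\mathcal H}\|b\|_{\mathcal H}.$$
Iteration gives
$$\|u_i^*b\|_{\mathcal H}\le\|(u_i^*)^{2^n}b\|_{\mathcal H}^{2^{-n}}\,\|b\|_{\mathcal H}^{1-2^{-n}}.$$
The forms are bounded and $\|u_i\|\le1$, so $\|(u_i^*)^{2^n}b\|_{\mathcal H}\le C\|b\|_{\mathcal A}$. Letting $n\to\infty$ shows that $h_i$ is a contraction, and it is self-adjoint by (F2).

By (F3), we have $b=\sum_ih_i(u_ib)$ in $\mathcal H$. The ranges of $h_1$ and $h_2$ thus span a dense subspace, which completes (1).

If $|\phi|\le\lambda w$, then $-\lambda Q_w\le Q_\phi\le\lambda Q_w$ by (F1). Hence $S(\phi)$ exists and has norm at most $\lambda$. The remaining assertions restate (F2) and (F4). ∎

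The next lemma is the unique continuation statement.

**Lemma 3.9.** *If two $\mathbf u$-flows $Q,Q'$ agree on $H$, then $Q_{\partial_2\psi}=Q'_{\partial_2\psi}$ for every $\psi\in\mathcal D$.*

*Proof.* Use Lemma 3.8, and put $T=S-S'$. Then $T$ vanishes on functions supported in $H$. For $\phi\in\mathcal D$, the operators $T_j=T(\partial_j\phi)$ commute with $h_1,h_2$ and satisfy $T_2h_1=T_1h_2$. Consequently,
$$T_2h_1h_2=T_1h_2^2=T_2h_2h_1,\qquad T_1h_1h_2=T_2h_1^2=T_1h_2h_1.$$

Let $\mathcal K$ be the closed span of the ranges of all $T(\partial_j\phi)$, with $j=1,2$ and $\phi\in\mathcal D$. These operators vanish on $\mathcal K^\perp$. The space $\mathcal K$ reduces $h_1$ and $h_2$, and the displayed identities show that $h_1$ and $h_2$ commute on it. We restrict to $\mathcal K$. The joint spectral projections of $h_1,h_2$ then commute with every $T(\partial_j\phi)$.

Fix $\psi\in\mathcal D$, and put $\psi_0=\partial_2\psi$. On $\ker h_2$, we have $T(\psi_0)h_1=0$, and $h_1$ is injective there. Hence $T(\psi_0)=0$ on $\ker h_2$.

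It remains to prove that $T(\psi_0)$ vanishes on the spectral subspace where $|h_2|\ge\theta$, for each $\theta>0$. On this subspace, $k=h_1h_2^{-1}$ is bounded and self-adjoint. For $t\in\mathbb R$ and $\phi\in\mathcal D$, we have
$$T(\partial_1\phi-t\,\partial_2\phi)=T(\partial_2\phi)(k-t).\tag{3.1}$$
Choose $\ell>0$ such that $p_1>-\ell$ on the support of $\psi_0$, and define
$$\phi_t(p)=\int_0^\ell\psi_0(p_1-s,\,p_2+ts)\,ds.$$
Then $\phi_t\in\mathcal D$, and
$$(\partial_1\phi_t-t\,\partial_2\phi_t)(p)=\psi_0(p)-\psi_0(p_1-\ell,\,p_2+t\ell).$$
The last term is supported in $H$. Hence (3.1) gives
$$T(\psi_0)=T(\partial_2\phi_t)(k-t).$$

For $|t|\le\|k\|$, the functions $\partial_2\phi_t$ are uniformly bounded and supported in a fixed compact set. Thus $\|T(\partial_2\phi_t)\|\le C$, with $C$ independent of $t$.

Partition $[-\|k\|,\|k\|]$ into intervals $I$ of length at most $\varepsilon$, and let $P_I$ be the corresponding spectral projections of $k$. Choosing $t\in I$ gives $\|T(\psi_0)P_I\|\le C\varepsilon$. The $P_I$ are mutually orthogonal and commute with $T(\psi_0)$. Therefore $\|T(\psi_0)\|\le C\varepsilon$ on the subspace under consideration. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

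The two maps in Proposition 3.4 may have different polar parts, so Lemma 3.9 does not apply to them directly. We compare them through the part of a flow that is detected on $H$.

**Lemma 3.10.** *Let $Q$ be a $\mathbf u$-flow, and put $\mathcal N=\{b\in\mathcal A:Q_{w1_H}(b,b)=0\}$. There is a $\mathbf u$-flow $R$ that agrees with $Q$ on $H$ and satisfies $R_\phi(b,c)=0$ for all $\phi\in\mathcal L$, $b\in\mathcal N$ and $c\in\mathcal A$.*

*Proof.* Apply Lemma 3.8 with $Q'=0$. Let $P$ be the projection onto the closure of the range of the positive operator $S(w1_H)$, and define
$$R_\phi(b,c)=\langle PS(\phi)Pb,c\rangle.$$
Condition (F1) is clear. Since $P$ commutes with $h_1$ and $h_2$, conditions (F2) and (F4) hold. Condition (F3) holds because $b$ and $\sum_iu_i^*u_ib$ define the same vector of $\mathcal H$.

If $\phi\in\mathcal L$ vanishes outside $H$, then $S(\phi)$ lies between two multiples of $S(w1_H)$, so $S(\phi)=PS(\phi)P$. Finally, $Pb=0$ for $b\in\mathcal N$. ∎

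*Proof of Proposition 3.4.* Let $\mathbf u$ be a polar part of $\nabla f(w)$. If $0\le\phi\le w$, then alignment gives
$$\|\nabla f(w)\|=\|\nabla f(\phi)\|+\|\nabla f(w-\phi)\|.$$
By Lemma 3.6, $\mathbf u$ is a polar part of $\nabla f(\phi)$. Put $\rho(\phi)=\sum_iu_i^*\partial_if(\phi)$. By linearity, $\rho(\phi)$ is Hermitian for every $\phi\in\mathcal L$, and it lies in $E_+$ if $\phi\ge0$. Since $\partial_if(\phi)$ is also Hermitian,
$$\partial_if(\phi)=u_i\rho(\phi)=\rho(\phi)u_i^*,\qquad \rho(\phi)=\rho(\phi)\sum_iu_i^*u_i.\tag{3.2}$$

Fix a positive functional $\omega$ on $E$, and define
$$Q_\phi(b,c)=\omega(c^*\rho(\phi)b).$$
This is a $\mathbf u$-flow. Indeed, (F2) and (F3) follow from (3.2), and (F4) follows from $\partial_1f(\partial_2\phi)=\partial_2f(\partial_1\phi)$. Construct $\mathbf u'$, $\rho'$ and $Q'$ from $f'$ in the same way, with the same $\omega$.

If $\phi\in\mathcal L$ vanishes outside $H$, then $\nabla f(\phi)=\nabla f'(\phi)$. By uniqueness of the modulus, $Q$ and $Q'$ agree on $H$. In particular, they define the same space $\mathcal N$ in Lemma 3.10.

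Write $\rho_H=\rho(w1_H)=\rho'(w1_H)$. By (3.2), we have $\rho_H(u_i^*-u_i'^*)=0$ and $\rho_H(1-\sum_iu_i^*u_i)=0$. Hence, for every $b\in\mathcal A$,
$$(u_i^*-u_i'^*)b\in\mathcal N,\qquad \Big(1-\sum_iu_i^*u_i\Big)b\in\mathcal N.\tag{3.3}$$

Let $R$ be the $\mathbf u'$-flow obtained from $Q'$ by Lemma 3.10. By (3.3), we have $R_\phi(u_i^*b,c)=R_\phi(u_i'^*b,c)$, and $R$ is also a $\mathbf u$-flow. It agrees with both $Q$ and $Q'$ on $H$. Applying Lemma 3.9 once with $\mathbf u$ and once with $\mathbf u'$, we find
$$Q_{\partial_2\psi}=R_{\partial_2\psi}=Q'_{\partial_2\psi}\qquad(\psi\in\mathcal D).$$
Together with (3.2), this gives
$$\omega\big(\partial_if(\partial_2\psi)\big)=R_{\partial_2\psi}(u_i^*,1)=R_{\partial_2\psi}(u_i'^*,1)=\omega\big(\partial_if'(\partial_2\psi)\big).$$

The real Lipschitz function $v=\omega\circ(f-f')$ therefore satisfies $\partial_1\partial_2v=\partial_2\partial_2v=0$ in the sense of distributions. So $\partial_2v$ is constant, and it is zero because $v$ vanishes on $H$. Since positive functionals separate the points of $E_h$, the map $f-f'$ depends only on $p_1$. ∎

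## 4. Embeddings of simple groups and their lattices

In this section, $G$ is a simple group of rank at least two.

**Proposition 4.1.** *One of the spaces $\Lambda$ of Section 3 embeds quasi-isometrically into $G$.*

*Proof.* In the non-archimedean case, this follows from (G1). Suppose that $G$ is a Lie group with centre $Z$. The adjoint group $G/Z$ is the identity component of a real algebraic group. By (G1), there is a quasi-isometrically embedding homomorphism from $\mathrm{SL}_3(\mathbb R)$ or $\mathrm{Sp}_4(\mathbb R)$ to $G/Z$.

Let $B$ be the subgroup of upper triangular matrices with positive diagonal. It is closed, cocompact, connected and simply connected, and it contains $\Lambda$. The restriction of the homomorphism to $B$ lifts to $G$. The lift is coarsely Lipschitz because $B$ is compactly generated. It satisfies the required lower bound because $G\to G/Z$ is coarsely Lipschitz. ∎

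**Proposition 4.2.** *A lattice $\Gamma$ in $G$ has no quasi-isometric embedding into a polar module.*

*Proof.* We first check that $\Gamma$ is undistorted in $G$. In the algebraic case, this is (G3). In the Lie case, let $\gamma\in\Gamma$. Applying (G3) to $G/Z$, we find $\gamma'\in\Gamma$ with the same image as $\gamma$ and with word length $O(|\gamma|+1)$ in $\Gamma$. The element $\gamma^{-1}\gamma'\in\Gamma\cap Z$ has length $O(|\gamma|+1)$ in $G$, and hence also in $\Gamma\cap Z$, by (G2). We may therefore equip $\Gamma$ with the metric $d$ of $G$.

The function $r(g)=d(g,\Gamma)$ descends to $\Gamma\backslash G$. We claim that it is integrable for the invariant probability measure $m$. We may assume that the generating set $\Sigma$ of $G$ is a Kazhdan set. Applying property (T) to $1_Y-m(Y)$ gives an $\varepsilon>0$ such that
$$\sup_{s\in\Sigma}m(Ys\setminus Y)\ge\varepsilon\,m(Y)\qquad\text{whenever }m(Y)\le\tfrac12.$$
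For $Y_t=\{r>t\}$, we have $Y_t\cup Y_ts\subset Y_{t-1}$. Thus $m(Y_{t-1})\ge(1+\varepsilon)m(Y_t)$ for large $t$. The measures $m(Y_t)$ decay exponentially, which proves the claim.

Suppose that $f:\Gamma\to E$ is a quasi-isometric embedding into a $q$-polar module. Choose a Borel map $\pi:G\to\Gamma$ with $d(g,\pi(g))=r(g)$, and a Borel fundamental domain $\Omega$ for $\Gamma\backslash G$. For $g\in G$ and $h\in\Omega$, put
$$F(g)(h)=f(\pi(hg))-f(\pi(h)).$$
We have
$$\big|d(\pi(hg),\pi(hg'))-d(g,g')\big|\le r(hg)+r(hg').$$
By invariance of $m$, the integral of the right-hand side over $\Omega$ equals $2\int r\,dm$, which is finite and independent of $g,g'$. Hence $F:G\to L^1(\Omega;E)$ is a quasi-isometric embedding.

Any finitely many of the functions $F(g)$ are constant on the atoms of one countable partition of $\Omega$. They therefore lie in a subspace isometric to an $\ell^1$-sum of copies of $E$. By Proposition 4.1 and Lemma 2.2, the space $\Lambda$ embeds quasi-isometrically into a $q$-polar module. This contradicts Theorem 3.1. ∎

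## 5. Main results

We now combine the preceding sections.

**Theorem 5.1.** *For a simple group $G$, the following are equivalent.*

1. *The rank of $G$ is zero or one.*
2. *$G$ embeds quasi-isometrically into $S_1$.*
3. *$G$ embeds quasi-isometrically into the predual of some von Neumann algebra.*
4. *$G$ embeds quasi-isometrically into some Banach lattice or unitary ideal of finite cotype.*

*Proof.* A group of rank zero is compact. In rank one, $G$ is quasi-isometric either to a locally finite tree or, by (G2), to the product of a finitely generated abelian group and a rank one symmetric space. Such a symmetric space embeds quasi-isometrically into a finite product of binary trees [7]. In every case, $G$ embeds into $\ell^1$. This is a Banach lattice of cotype two and a subspace of $S_1$, so (1) implies (2) and (4). Clearly (2) implies (3).

Suppose that the rank is at least two and that (3) or (4) holds. By Proposition 4.1, the space $\Lambda$ embeds into the same target. Since $\Lambda$ is countable, a Banach lattice target may be replaced by a separable sublattice. Lemma 2.3 then gives an embedding into a polar module, contradicting Theorem 3.1. ∎

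The theorem applies equally to the symmetric space or Bruhat–Tits building of $G$, since this space is quasi-isometric to the quotient of $G$ by its centre.

**Theorem 5.2.** *Let $\Gamma$ be a lattice in a simple group of rank at least two. Then $\Gamma$ has no bi-Lipschitz embedding into the predual of a von Neumann algebra. Moreover, the infimum of the distortions of embeddings of its ball of radius $R$ into such spaces tends to infinity with $R$.*

*Proof.* The infimum is non-decreasing in $R$. If it were bounded, then after rescaling, all balls would embed into $1$-polar modules with the same constant, by Lemma 2.3(1). Lemma 2.2 would then give an embedding of $\Gamma$ into a polar module, contradicting Proposition 4.2. This proves the second assertion, which implies the first. ∎

**Theorem 5.3.** *Let $\Gamma$ be as above, and let $E$ be a Banach lattice or a unitary ideal. Then $\Gamma$ has a bi-Lipschitz embedding into $E$ if and only if $E$ has no finite cotype.*

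*Proof.* If $E$ has finite cotype, apply Lemma 2.3 and Proposition 4.2, passing to a separable sublattice in the lattice case. If $E$ has no finite cotype, then every locally finite metric space has a bi-Lipschitz embedding into $E$ by [2]. ∎

**Corollary 5.4.** *There is a group acting properly and cocompactly on a two-dimensional CAT(0) complex that has no bi-Lipschitz embedding into any noncommutative $L^1$-space.*

*Proof.* Take a cocompact lattice in $\mathrm{SL}_3(\mathbb Q_p)$, acting on its building, and apply Theorem 5.2. ∎
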